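\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{question}[lemma]{Question}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newenvironment{proofofclaim}{\begin{proof}[Proof of claim]}{\end{proof}}
\numberwithin{equation}{section}
\DeclareMathOperator{\Cay}{Cay}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cart}{\mathbin{\square}}

\title{Abelian Cayley graphs of large degree have Hamilton decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the edges of every connected Cayley graph of sufficiently large degree on a finite abelian group can be partitioned into Hamilton cycles and at most one perfect matching. This settles a 1984 conjecture of Alspach for all large degrees, with no condition on the order or the structure of the group.
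\end{abstract}

\maketitle

\section{Introduction}

A \emph{Hamilton decomposition} of a regular graph is a partition of its edges into Hamilton cycles and, if the degree is odd, one perfect matching. The oldest example is Walecki's decomposition of the complete graph. Finding one is typically much harder than finding a single Hamilton cycle, because no edge may be wasted.

Given a finite abelian group $A$ and a set $S=-S\subseteq A\setminus\{0\}$ of \emph{generators}, the Cayley graph $\Cay(A,S)$ joins each $x\in A$ to $x+s$ for all $s\in S$. Complete graphs, hypercubes and powers of cycles are all of this form. Every connected graph of this form on at least three vertices is Hamiltonian (see \cite{CQ}), and Alspach \cite{Al} proposed the following strengthening.

\begin{conjecture}\label{conj}
Every connected Cayley graph of even degree on a finite abelian group has a Hamilton decomposition.
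\end{conjecture}

Bryant and Dean \cite{BD} showed that commutativity cannot be dropped. Earlier work on Conjecture~\ref{conj} is of three kinds. The first concerns small degrees: Bermond, Favaron and Mah\'eo \cite{BFM} settled degree four, and many cases of degree six were treated by Dean \cite{De}, Westlund \cite{We} and others. The second concerns special sets $S$. Liu \cite{L1,L2} proved the conjecture for minimal generating sets of groups of odd order, and under a stronger minimality assumption for groups of even order, while Alspach, Bryant and Dyer \cite{ABD} proved it for Paley graphs. The third comes from general theorems on dense graphs, which cover large $n$-vertex regular graphs that have degree at least $n/2$ \cite{CKLOT} or are robust expanders of linear degree \cite{KO}.

Our main result confirms the conjecture, together with its analogue for odd degree, as soon as the degree exceeds an absolute constant.

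\begin{theorem}\label{thm:main}
There is a constant $d_0$ such that every connected Cayley graph of degree $d\geq d_0$ on a finite abelian group has a Hamilton decomposition.
\end{theorem}

\noindent We do not compute $d_0$, and our proof says nothing about smaller degrees.

In Theorem~\ref{thm:main}, the order of $A$ may be arbitrarily large in terms of $d$ and the graph need not expand, so neither union bounds nor global absorbers are available. Our starting point is the way in which Lang, M\"uyesser, Schacht and Schildkraut \cite{LMSS} overcame the same obstacle when finding a Hamilton cycle in Dirac subgraphs of powers of cycles. They run the absorption method locally. The Lov\'asz local lemma provides a reservoir that looks random near every vertex, each element of the reservoir receives its own small gadget, and loose ends are joined by connections of bounded congestion. We carry out this plan for all $\lfloor d/2\rfloor$ cycles at once. Our reservoir consists of edges, and what is absorbed is the damage that an arbitrary recolouring of the reservoir does to the cycles of a $2$-factorization.

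\subsection{Graphs with small cuts}

Conjecture~\ref{conj} can be completely tight even for large degree. For even $m$, the product $K_m\cart K_2$ has degree $m$ and only $m$ edges between its two cliques, so every cycle of a decomposition must use exactly two of them. More generally, almost all of $S$ may lie in a subgroup of order $O(d)$ whose many cosets are held together by a few generators. Like powers of cycles, these graphs are locally dense and globally sparse. We cannot afford to spend any edges between their cosets on gadgets. In Section~\ref{sec:dense}, we instead share out these edges exactly and correct the resulting errors inside the cosets.

\subsection{Some open problems}

Apart from the degrees below $d_0$, it would be interesting to know how much commutativity is needed. We mainly use it to translate short paths along generators, which suggests the following question.

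\begin{question}
Does every connected Cayley graph of sufficiently large degree on a finite nilpotent group have a Hamilton decomposition?
\end{question}

\section{Proof overview}

\subsection{Notation}

Throughout, $G=\Cay(A,S)$ and $d=|S|$. We do not assume that $G$ is connected unless we say so. The edge $\{x,x+s\}$ has \emph{direction} $\pm s$. We view a $2$-factorization as an edge-colouring. A \emph{square} is a $4$-cycle of the form $x,x+a,x+a+b,x+b$. If its opposite edges have equal colours, then \emph{switching} it exchanges the two colours. This preserves the degree of every vertex in every colour. If the two edges of one colour lie on different cycles, then these cycles merge. Switching squares is the classical tool in this area; see for example \cite{BFM,L1,ELP}.

We fix a large integer $M$, then a power of two $\ell$ that is large in terms of $M$, and set
\[B=1000M,\qquad L=2^{\ell/2}.\]
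Asymptotic notation refers to $d\to\infty$. Implicit constants may depend on $M$ and $\ell$, but not on $A$ or $S$. The letter $K$ denotes a positive constant that is \emph{independent of $M$ and $\ell$} and may change from line to line.

\subsection{Proof sketch}

Suppose for now that $d$ is even. We would like to start from a $2$-factorization and merge its cycles by switching squares. The difficulty is that a switch which merges two cycles of one colour may split a cycle of the other. We control this using the following structure.

\begin{definition}
A \emph{scaffold} on $G$ is a $2$-factorization $F_1,\dots,F_{d/2}$ together with a family of edge-disjoint monochromatic paths, called \emph{pieces}, of two kinds.
\begin{itemize}
\item A \emph{track} is a directed path $x_{-1}x_0\dots x_{M+1}$. Its first and last edges are \emph{ports} and the others are \emph{track edges}. For $0\le h\le M$, the vertex $x_h$ has \emph{height} $h$ in the colour of the track.
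\item A \emph{comb} is a path with $3$, $5$, $7$ or $9$ edges, which are alternately \emph{ports} and \emph{marked edges}, starting with a port. Each marked edge has a \emph{type} in $\{1,2,3\}$.
\end{itemize}
An edge in no piece is \emph{idle}, and a path is idle if all its edges are.
\end{definition}

The marked edges form our reservoir. Note that those of any one colour form a matching. We use a random scaffold with long cycles and a bounded range of dependence.

\begin{lemma}[Random scaffold]\label{lem:scaffold}
Let $d$ be large and even. There are a partition of $S$ into symmetric sets of size at most $2\ell+2$, called \emph{units}, and a random scaffold with translation-invariant law, such that each colour belongs to one unit and uses only its directions, and the following hold.
\begin{enumerate}
\item[(S1)] Every monochromatic cycle has length at least $L$. Every monochromatic path with $5B$ edges contains a marked edge of type $2$.
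\item[(S2)] Call a pair $(U,x)$ of a unit and a vertex a \emph{site}, and let its \emph{state} be the restriction of the scaffold to the ball of radius $20B$ around $x$ in $\Cay(A,U)$. There is a constant $r\ge100B$ with the following property. Let $D_U$ be the ball of radius $r$ around $0$ in $\Cay(A,U)$, and call $(U,x)$ and $(U,y)$ \emph{close} if $x-y\in D_U$. Then any two families of sites with no close pair between them have independent states. Moreover, every event determined by $O(1)$ sites has probability $0$ or $\Omega(1)$.
\item[(S3)] Let $Y\subseteq A$ with $|Y|\le4$. For all but $o(d)$ generators $c$, the edges $\{y,y+c\}$ with $y\in Y$ are pairwise disjoint and have a common colour with probability at least $\ell^{-3}$.
\item[(S4)] Conditionally on the colouring,
\begin{enumerate}
\item[(a)] a given monochromatic path is a piece with probability at most $K/M$;
\item[(b)] a given directed monochromatic path with $M+2$ edges is a track with probability at least $1/(KM)$;
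\item[(c)] a given monochromatic path with at most $M+2$ edges is idle with probability at least $1/2$;
\item[(d)] any $16$ or fewer given edges are all marked, with prescribed types, with probability at least some $p_0=p_0(M)>0$, provided that those of the same colour are disjoint and no monochromatic path with $3B$ edges contains five of them.
\end{enumerate}
\end{enumerate}
\end{lemma}

For a subgraph $Q$ with prescribed edge colours, we write $\pi(Q)$ for the probability that $Q$ is \emph{present}, meaning that its edges have these colours. We only consider $Q$ with $\pi(Q)>0$.

The next notion plays the role of the distributed sets of \cite{LMSS}.

\begin{definition}
A \emph{test at a vertex $v$} is an average $Z$ of $N=\Omega(d)$ random variables of absolute value $O(1)$, such that each is determined by $O(1)$ sites within distance $O(1)$ of $v$ in $G$, and each site is used by $O(N/d)$ of them. The test is \emph{passed} if $|Z-\mathbb EZ|\le d^{-1/3}$. A property holds \emph{typically} if there is a family of tests, $d^{O(1)}$ at each vertex, such that the property holds whenever all of them are passed.
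\end{definition}

\begin{lemma}[Local distribution]\label{lem:typical}
Any bounded number of typical properties hold simultaneously with positive probability.
\end{lemma}

Let $E_i$ be the set of marked edges of colour $i$ and type $2$ or $3$. A \emph{replacement} is a sequence of edge-disjoint matchings $N_1,\dots,N_{d/2}$ with $V(N_i)=V(E_i)$, each edge of which either lies in $\bigcup_jE_j$ or is a non-edge of $G$. Replacing $E_i$ by $N_i$ may cut the cycles of $F_i$ into many parts. Our absorber allows us to ignore these cuts.

\begin{lemma}[Absorber construction]\label{lem:absorber}
Typically, the following holds. For every replacement such that each graph $F_i\cup N_i$ is connected, the graph $(G-\bigcup_iE_i)\cup\bigcup_iN_i$ has a Hamilton decomposition.
\end{lemma}

It remains to find such a replacement. Call a $d$-regular graph \emph{wide} if every cut with at least $L$ vertices on each side has at least $\sqrt L\,d$ edges.

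\begin{lemma}[Cycle connection]\label{lem:connect}
Suppose that every component of $G$ is wide. Typically, the marked edges of type $2$ can be recoloured by a sequence of switches so that, for each $i$, adding to $F_i$ the edges that now have colour $i$ gives a graph with the same components as $G$.
\end{lemma}

The last two lemmas deal with graphs that are not wide. In both, $d$ may be odd.

\begin{lemma}[Small cuts]\label{lem:cuts}
If $G$ is connected and not wide, then there is a subgroup $H\le A$ with $|H|=O(d)$ and $|S\setminus H|=O(1)$.
\end{lemma}

\begin{lemma}[Dense cosets]\label{lem:dense}
Consider a sequence of connected graphs $\Cay(A,S)$ with $d\to\infty$, and subgroups $H\le A$ with $|H|=O(d)$ and $|S\setminus H|=o(d)$. Then all but finitely many of these graphs have a Hamilton decomposition.
\end{lemma}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
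First let $d$ be even. By Lemmas~\ref{lem:cuts} and~\ref{lem:dense}, we may assume that $G$ is wide. By Lemmas~\ref{lem:scaffold} and~\ref{lem:typical}, some scaffold satisfies the conclusions of both Lemma~\ref{lem:absorber} and Lemma~\ref{lem:connect}. Recolour as in Lemma~\ref{lem:connect}, and let $N_i$ be the set of edges in $\bigcup_jE_j$ that now have colour $i$. This is a replacement with every $F_i\cup N_i$ connected, so $G$ has a Hamilton decomposition.

Now let $d$ be odd, so that $S$ contains an involution $s$. The edges of direction $s$ form a perfect matching, so we are done by the even case if $S\setminus\{s\}$ generates $A$. Otherwise $G=X\cart K_2$, where $X$ is a connected abelian Cayley graph of degree $d-1$. If $|V(X)|\le2d$, apply Lemma~\ref{lem:dense} with $H=A$. If $|V(X)|>2d$, take a Hamilton decomposition of $X$ and greedily choose pairwise disjoint edges, one from each cycle; at each step fewer than $2d$ edges of the current cycle are blocked. Join the two copies of each cycle by switching the square spanned by the two copies of its chosen edge. This gives $(d-1)/2$ Hamilton cycles of $G$ and leaves a perfect matching.
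\end{proof}

We prove Lemmas~\ref{lem:typical} and~\ref{lem:cuts} in Section~\ref{sec:general}, Lemma~\ref{lem:connect} in Section~\ref{sec:connect}, Lemma~\ref{lem:absorber} in Section~\ref{sec:absorber}, Lemma~\ref{lem:scaffold} in Section~\ref{sec:scaffold} and Lemma~\ref{lem:dense} in Section~\ref{sec:dense}.

\section{General lemmas}\label{sec:general}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Each site is close to $O(1)$ others, so by (S2) the terms of a test have a dependency graph of maximum degree $O(N/d)$. Janson's inequality \cite{Ja} states that an average of $N$ variables in $[0,1]$, with a dependency graph of maximum degree $D$, deviates from its mean by more than $t$ with probability at most $2\exp(-2t^2N/(D+1))$. Hence a test fails with probability at most $\exp(-\Omega(d^{1/3}))$. A test at $v$ is independent of the family of all tests beyond some bounded distance from $v$, and only $d^{O(1)}$ tests are nearer than that. The Lov\'asz local lemma \cite{AS} completes the proof.
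\end{proof}

The next lemma turns fractional solutions of low congestion into disjoint ones.

\begin{lemma}[Disjoint selection]\label{lem:select}
Consider finitely many finite multigraphs whose edges, called \emph{options}, have nonnegative weights. Each option uses at most $a$ \emph{resources}, and the \emph{load} of a resource is the total weight of the options using it. Suppose that all loads are at most $w>0$ and that every cut of every multigraph has weight at least $5aw$. Then we can choose a spanning tree in each multigraph so that no two chosen options share a resource.
\end{lemma}

\begin{proof}
Scale all weights, and $w$, by a large factor. Replace each option of weight $x$ by $\lceil x\rceil$ parallel copies, and say that two copies conflict if they share a resource. Each copy has at most $1.1aw$ conflicts. Since a $2b$-edge-connected multigraph has $b$ edge-disjoint spanning trees \cite{NW}, the direct sum of the graphic matroids has $\lfloor2.5aw\rfloor$ disjoint bases. Aharoni and Berger \cite{AB} proved that, given a matroid with $2D$ disjoint bases and a graph of maximum degree at most $D$ on its ground set, some basis is independent in the graph. Such a basis gives the required trees.
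\end{proof}

\noindent Applied to multigraphs on two vertices, the lemma selects one option from each of several lists.

We finish with a version of the atom argument of Mader \cite{Ma}.

\begin{proof}[Proof of Lemma~\ref{lem:cuts}]
Write $\partial Z$ for the number of edges leaving a set $Z$. Among the sets with $L\le|Z|\le|A|-L$, choose one that minimizes $\partial Z$ and, subject to this, $|Z|$. Then $|Z|\le|A|/2$ and $\partial Z<\sqrt L\,d$. Also $|Z|>d/2$, since otherwise $\partial Z\ge Ld/2$.

Suppose that a translate $Z'$ of $Z$ has $|Z\cap Z'|\ge L$. Then $|Z\cup Z'|\le|A|-L$, so submodularity gives $\partial(Z\cap Z')\le\partial Z$, and hence $Z'=Z$. Let $H=\{g:Z+g=Z\}$. Every $s\in S\setminus H$ contributes at least $|Z|-L\ge|Z|/2$ to
\[\partial Z=\sum_{s\in S}|(Z+s)\setminus Z|.\]
Therefore $|S\setminus H|\le4\sqrt L$. As $G$ is connected, at least one such $s$ exists, so $|H|\le|Z|\le2\sqrt L\,d$.
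\end{proof}

\section{Connecting cycles}\label{sec:connect}

An edge of $G$ between two cycles of $F_i$ is unlikely to be marked. We therefore translate it, along with parts of both cycles, to a place where all the marks that we need exist.

\begin{proof}[Proof of Lemma~\ref{lem:connect}]
A \emph{hook of colour $i$} is a coloured path $\Sigma$ made of two paths of colour $i$, each with between $3$ and $6B$ edges, joined by a \emph{central edge} $e$ of another colour. Let $g,g'$ be its end edges and let $f,f'$ be its edges adjacent to $e$. There is a number $R\le\ell^{C}$, with $C$ depending only on $M$, that bounds the number of hooks with a given colour and central direction through a given vertex.

Let $c,b$ be generators from distinct units that do not occur in $\Sigma$. We say that $(c,b)$ \emph{suits} $\Sigma$ if
\begin{itemize}
\item $\Sigma+c$ and $\Sigma+c+b$ are present;
\item the four edges $\{y,y+c\}$ with $y\in g\cup g'$ have a common colour, as do the four edges $\{y,y+b\}$ with $y\in(f\cup f')+c$;
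\item these eight edges, the translates of $g,g',f,f',e$ by $c$, and the translates of $f,f',e$ by $c+b$ are sixteen marked edges of type $2$, distinct from each other and from $g,g'$.
\end{itemize}
For all but $o(d^2)$ pairs $(c,b)$, no site of $\Sigma+c$ is close to one of $\Sigma+c+b$, and (S3) applies to both sets of four edges. By (S2)--(S4), such a pair suits $\Sigma$ with probability at least $p_0\ell^{-6}\pi(\Sigma)^2$. Hence the following hold typically, for every hook $\Sigma$ and every vertex $v$.
\begin{enumerate}
\item[(i)] At least $\frac12p_0\ell^{-6}\pi(\Sigma)^2d^2$ pairs suit $\Sigma$.
\item[(ii)] The hook $\Sigma+c$ is present for at most $2\pi(\Sigma)d$ generators $c$.
\item[(iii)] The sum of $1/\pi(\Sigma)$ over the present hooks through $v$ is at most $2Rd^2$.
\end{enumerate}
The tests average over $(c,b)$ in (i), over $c$ in (ii), and over the colour and central direction in (iii).

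A \emph{route} is a triple $(\Sigma,c,b)$ where $\Sigma$ is present, $g$ and $g'$ are marked with type $2$, and $(c,b)$ suits $\Sigma$. Its weight is $(\pi(\Sigma)d)^{-2}$. A route provides three \emph{moves} on disjoint sets of at most ten edges of type $2$. The first switches the square spanned by $g$ and $g+c$, and the second does the same for $g'$. The third switches the square spanned by $f+c$ and $f+c+b$, then the analogous square for $f'$, and finally the square spanned by $e+c$ and $e+c+b$. It gives colour $i$ to $e+c$. If $e=xx'$, then the three moves create edges of colour $i$ that join the cycles of $F_i$ through $x$ and $x+c$, through $x'$ and $x'+c$, and through $x+c$ and $x'+c$, respectively.

For each colour $i$ and each component of $G$, form the multigraph whose vertices are the cycles of $F_i$ in that component and whose options are these moves. A move has the weight of its route, and its resources are its edges. By (S1) and wideness, any cut of this multigraph is crossed by at least $\sqrt L\,d$ edges of $G$. By (S1), each of them is central in a present hook of colour $i$ whose end edges have type $2$. Every route on this hook has a move that crosses the cut. By (i), the cut has weight at least $\frac12p_0\ell^{-6}\sqrt L\,d$.

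Now we bound the load of an edge $y$. It lies in at most $2Rd$ present hooks, since it determines their colour or their central direction. By (ii), the routes in which a given hook is $\Sigma$, $\Sigma+c$ or $\Sigma+c+b$ have total weight at most $12$. In any other route using $y$, either $y$ has direction $\pm c$ and meets $\Sigma$, or it has direction $\pm b$ and meets $\Sigma+c$. By (ii), each present hook $\Sigma'$ meeting $y$ accounts for weight at most $8/(\pi(\Sigma')d)$ in this way. By (iii), the load of $y$ is thus at most $24Rd+32Rd$.

Since $\sqrt L=2^{\ell/4}$ and $R\le\ell^C$, Lemma~\ref{lem:select} applies when $\ell$ is large in terms of $M$. Performing the selected moves gives the required recolouring.
\end{proof}

\section{Construction of the absorber}\label{sec:absorber}

We give every piece a gadget that puts all of its ports on one cycle. Each gadget disturbs at most $K$ tracks, which need gadgets of their own. This is affordable because a track offers $M$ edges and needs only one gadget.

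A few units satisfy too many additive relations and need separate treatment. Call a unit $U$ \emph{wild} if it meets $D_J\cup(D_{U'}+J-J)$ for more than $d^{3/2}$ ordered pairs $(U',J)$ of units, and \emph{tame} otherwise. Colours and generators inherit these names. Each of the at most $d^2$ pairs gives a set of size $O(1)$, so only $O(\sqrt d)$ units are wild.

\subsection{Gadgets}

Call a square with two colours on opposite pairs of edges \emph{level} if it consists of track edges and, in each of the two colours, diagonally opposite vertices have the same height. Switching a level square replaces, in each colour, one neighbour of each of its vertices by another neighbour of the same height.

Let $P$ be a piece of colour $i$ with ports $e_1,\dots,e_t$, where $2\le t\le5$. Take generators $c_1,\dots,c_t$ and write $c_I=\sum_{a\in I}c_a$ for $I\subseteq[t]$. The paths $P+c_I$ with $I\ne\emptyset$ are the \emph{copies} of $P$. For $a\notin I$, the square spanned by $e_a+c_I$ and $e_a+c_I+c_a$ is a \emph{link}, and its other two edges are its \emph{rungs}. A \emph{gadget} for $P$ requires every copy to be an idle path of colour $i$, and makes the following demand of every link.

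If $i$ is wild, the two rungs must be marked edges of type $1$ with a common tame colour.

If $i$ is tame, let the link have vertices $u,v,v+c,u+c$, where $uv=e_a+c_I$ and $c=c_a$. The link comes with a generator $b$, a colour $j\neq i$, and distinct elements $\alpha,\beta$ of the unit of $j$. Consider the path
\[(w_0,\dots,w_6)=(u,\ u+c,\ u+c+b,\ u+b,\ v+b,\ v,\ v+c).\]
Put $g_r=w_rw_{r+1}$, and let $\sigma_r=\alpha$ for even $r$ and $\sigma_r=\beta$ for odd $r$. We demand the following.
\begin{enumerate}
\item[(G1)] For $0\le r\le5$, the edges $g_r$ and $g_r+\sigma_r$ are track edges of the same colour. In this colour, $w_r$ has the same height as $w_{r+1}+\sigma_r$, and $w_{r+1}$ has the same height as $w_r+\sigma_r$.
\item[(G2)] For some $h$ and all $0\le r\le6$, the path $(w_r+\sigma_{r+1},w_r,w_r+\sigma_r)$ consists of track edges of colour $j$ and has heights $(h+r-1,h+r,h+r+1)$.
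\end{enumerate}
The six squares spanned by $g_r$ and $g_r+\sigma_r$ are then level, and switching them gives colour $j$ to the path $w_0\dots w_6$. If we afterwards switch the link, this path becomes $w_0w_5w_4w_3w_2w_1w_6$. \emph{This last switch does not change the vertex set of any cycle of colour $j$.}

Finally, all squares of a gadget must be edge-disjoint, except that each link of a tame colour shares its rungs $g_0,g_5$ with two of its level squares. The \emph{resources} of a gadget are the edges of its squares other than the ports of $P$. No resource is a port.

\begin{lemma}[Gadget construction]\label{lem:gadgets}
Typically, we can choose a gadget for every piece so that no two share a resource.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:absorber} given Lemma~\ref{lem:gadgets}]
Start from the $2$-factors $(F_i-E_i)\cup N_i$ and switch all level squares of all gadgets. Then process the links one at a time, first those of wild colours and then those of tame colours. We switch a link of colour $i$ exactly when its two edges of colour $i$ lie on different cycles.

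Fix a colour $i$. Let $F$ be its $2$-factor just before the wild links are processed if $i$ is wild, and just before the tame links are processed if $i$ is tame. Then $F$ contains $N_i$ and all idle edges and ports of $F_i$. Every later switch either merges two cycles of colour $i$ or preserves their vertex sets. So each cycle of $F$ has all its vertices on a single final cycle, and the same is true of each link of colour $i$.

Call a vertex \emph{anchored} if it is incident with an idle edge or a port of $F_i$. The copies of a piece of colour $i$ are paths in $F$, and the links join them to each other and to all ports of the piece. Hence the ends of these ports lie on one final cycle. Walking around a cycle of $F_i$, we see that all its anchored vertices lie on one final cycle. The ends of the edges of $N_i$ are anchored and $F_i\cup N_i$ is connected, so all anchored vertices lie on one final cycle.

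A vertex that is not anchored is incident with two track edges of $F_i$, and so has a neighbour of greater height. Only level switches have changed its edges, so this remains true in $F$. Therefore every cycle of $F$ contains an anchored vertex, and colour $i$ ends up as a Hamilton cycle.
\end{proof}

\subsection{Proof of the gadget lemma}

\begin{proof}[Proof of Lemma~\ref{lem:gadgets}]
A \emph{candidate} is a directed path $P$ with $3$, $5$, $7$, $9$ or $M+2$ edges, all prescribed to have some colour $i$. Its length determines which edges would be its ports. Let $U$ be the unit of $i$. A \emph{parameter} $\lambda$ consists of $c_1,\dots,c_t$ and, if $i$ is tame, a pair $(b,j)$ for each link. Let $\Lambda$ be the set of parameters.

We read $P$ and its copies at the sites $(U,x+c_I)$, where $x$ is the first vertex of $P$. For wild $i$, we read the rungs of a link at $u$ and $v$ in the unit of $c$. For tame $i$, put $e=v-u$. We read (G1) and (G2) at the following positions relative to $u$:
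\[
\begin{array}{ll}
\text{in the unit of }c:& 0,\ \alpha,\ b,\ b+\alpha,\ e,\ e+\beta;\\
\text{in the unit of }b:& c,\ c+\beta,\ e,\ e+\alpha;\\
\text{in the unit of }j:& 0,\ c,\ c+b,\ b,\ e+b,\ e,\ e+c;\\
\text{in }U:& b,\ b+\beta.
\end{array}
\]
Call $\lambda$ \emph{generic} if $U$ and the units of the entries of $\lambda$ are all distinct, and no two of the sites just listed are close for any choice of the pairs $(\alpha,\beta)$. For wild $i$, we allow the two sites of one link to be close, and we also require each $c_a$ to be tame and to satisfy (S3) with $Y=e_a$. For generic $\lambda$, the squares of a gadget are edge-disjoint in the required sense.

\begin{claim}\label{cl:generic}
For every candidate, all but $o(|\Lambda|)$ parameters are generic.
\end{claim}
\begin{proofofclaim}
Choose $\lambda$ uniformly. Two of the units coincide with probability $O(1/d)$. Consider two listed sites in the same unit. By inspection, their difference contains exactly one element of some other unit, with coefficient $\pm1$. For instance, sites in the unit of $c_a$ that come from different links differ by an expression containing some $c_{a'}$ with $a'\neq a$. If this element can be taken to be one of the $c_a$, $b$, $\alpha$ or $\beta$, reveal its unit last. As units are disjoint and have bounded size, the two sites are close with probability $O(1/d)$.

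The only other differences occur within one link. They are $\pm e$ in the unit of $c$ or $j$, and $\pm(e+\beta-\alpha)$ in the unit of $c$. If $U$ is tame, these give close sites with probability $O(d^{-1/2})$ by definition. If $U$ is wild, they are exempt, and the additional requirements fail with probability $o(1)$.
\end{proofofclaim}

We define a random weight $W(P,\lambda)=O(1)$. It is zero unless $\lambda$ is generic. Otherwise it is the sum, over all choices of the pairs $(\alpha,\beta)$, of the product of the following factors.
\begin{enumerate}
\item[(F1)] For each copy, $1/\pi(P)$ times the indicator that it is an idle path of colour $i$.
\item[(F2)] For tame $i$, each link and each $r$, the indicator of (G1) times $M/\pi(g_r)$, where $g_r$ carries its actual colour.
\item[(F3)] For tame $i$ and each link, the indicator of (G2) times $(M/\pi(Q))^6$, where $Q$ is the path $(\beta,0,\alpha)$ in colour $j$.
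\item[(F4)] For wild $i$ and each link, the indicator that its rungs are as demanded, divided by the probability of this event.
\end{enumerate}
For fixed pairs $(\alpha,\beta)$, these factors are independent of each other and of the event that $P$ is a piece. By (S4), each factor (F1) has mean between $1/2$ and $1$, and each factor (F4) has mean $1$.

Given the colouring, (S4) shows that a monochromatic path with one or two edges consists of track edges with prescribed consecutive heights with probability between $1/(KM)$ and $K/M$. By translation invariance, a factor (F2) therefore has mean between $1/K$ and $K$, and its mean stays at most $K$ if we condition on the state of one of its two sites. The same holds for a factor (F3) after summing over $(\alpha,\beta)$. Indeed, the state at any one $w_r$ determines $\alpha$, $\beta$ and $h$, and each of the other six sites then complies with probability within a factor $K$ of $\pi(Q)/M$, provided $1\le h\le M-7$.

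It follows that $\mathbb EW(P,\lambda)\ge1/K$ for generic $\lambda$. The average over $\lambda$ is a test, so typically
\begin{equation}\label{eq:total}
\frac1{|\Lambda|}\sum_{\lambda\in\Lambda}W(P,\lambda)\ge\frac1K\qquad\text{for every candidate }P.
\end{equation}
If $P$ is a piece and $W(P,\lambda)>0$, then $\lambda$ determines a gadget for $P$. We give it weight $W(P,\lambda)/|\Lambda|$.

\begin{claim}\label{cl:load}
Typically, every resource has load at most $K/M$.
\end{claim}
\begin{proofofclaim}
A marked edge is used only by the $O(\sqrt d)$ wild colours, and it determines some $c_a$ up to sign. Its load is therefore $O(d^{-1/2})$.

Let $y$ be any other resource. Fix its \emph{role}, meaning the length of $P$, whether $i$ is tame, and the position and orientation of $y$ in the gadget. There are at most $K$ roles. The \emph{shape} of a candidate is its class under translation. Given $i$, the shape, $\lambda$ and the pairs $(\alpha,\beta)$, at most one candidate puts $y$ in this role. Fix a possible state of the site at an end of $y$ in the unit of $y$, and substitute it into the factor in which $y$ occurs. The load of $y$ in this role becomes a function $Z$ of the other sites.

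By (S4), a candidate $P$ is a piece with probability at most $K\pi(P)/M$. For each colour, the sum of $\pi(P)$ over all shapes of a given length is $2$. There are three cases.
\begin{itemize}
\item The edge $y$ lies in a copy. Then the fixed state determines $i$ and the shape, and the factor $1/\pi(P)$ of this copy cancels $\pi(P)$.
\item The edge $y$ is $g_3$ or $g_3+\beta$ for some link. Then a specified port of $P$ has the direction of $y$. Since each edge has only one colour, the sum of $\pi(P)$ over all colours and shapes with this property is at most $2$.
\item Otherwise $y$ determines, up to sign, one of the entries $c_a$, $b$ or $j$. At most a fraction $2/d$ of the parameters remain, while the sum of $\pi(P)$ over all colours and shapes is $d$.
\end{itemize}
In each case, the above bounds on the factors give $\mathbb EZ\le K/M$.

Group the summands of $Z$ according to $(i,\lambda)$. This gives $O(|\Lambda|)$ terms, each of size $O(1/|\Lambda|)$ and each determined by $O(1)$ sites. The edge $y$ fixes just one of the units involved, so a site in any other unit is used by $O(|\Lambda|/d)$ terms. The same is true of a site in the unit of $y$: as in Claim~\ref{cl:generic}, its position relative to $y$ contains exactly one element of some other unit, and that unit is free to vary. So $Z$ is a bounded multiple of a test. We include these tests for all edges, roles and states.
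\end{proofofclaim}

A gadget has at most $K$ resources. As $M$ is large, \eqref{eq:total} and Claim~\ref{cl:load} allow us to apply Lemma~\ref{lem:select}, with one list for each piece.
\end{proof}

\section{The random scaffold}\label{sec:scaffold}

In this section, we prove Lemma~\ref{lem:scaffold}. If a generator $s$ has order at least $L$, then $\{\pm s\}$ can serve as a unit with one colour. The work lies in the generators of small order.

\subsection{Bundles}

A \emph{bundle} is a set $U=\{\pm s_1,\dots,\pm s_\ell\}$ of generators of order less than $L^3$, either all or none of which are involutions, together with a prime $p$ and a homomorphism $\varphi\colon\gen U\to\ZZ_p^\ell$ sending $s_1,\dots,s_\ell$ to the standard basis. It \emph{detects} the elements of $\gen U\setminus\ker\varphi$.

\begin{claim}\label{cl:bundles}
There are disjoint bundles that cover all but at most $\sqrt d$ generators of order less than $L^3$, such that each element of $A$ is detected by $o(d)$ of them.
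\end{claim}
\begin{proofofclaim}
Choose bundles one at a time. Call an element popular if at least $d/\log\log d$ of the bundles so far detect it. There are $O(\log\log d)$ popular elements, all of bounded order, so they generate a subgroup $\Pi$ of order $(\log d)^{O(1)}$. Suppose that more than $\sqrt d$ generators of order less than $L^3$ remain. Their images in $A/\Pi$ generate a group of bounded exponent and order at least $d^{1/3}$, which maps onto $\ZZ_p^{2\ell}$ for some prime $p$. Some $2\ell$ of these generators map to a basis, and among them are $\ell$ involutions or $\ell$ non-involutions. Projecting to these $\ell$ coordinates gives a new bundle that detects no popular element.
\end{proofofclaim}

For a bundle, $\varphi$ induces a covering map from $\Cay(\gen U,U)$ to a multigraph on $\ZZ_p^\ell$. This is the Cartesian product of $\ell$ cycles of length $p$ if $p$ is odd. If $p=2$, it is the $\ell$-cube, with doubled edges in the case of non-involutions. The product of two cycles has a Hamilton decomposition (for example by \cite{BFM}). Hence, if $X$ decomposes into Hamilton cycles, so does $X\cart X$. As $\ell$ is a power of two, our multigraph decomposes into at most $\ell$ Hamilton cycles.

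We colour $\Cay(A,U)$ by choosing an independent uniform origin in each coset of $\gen U$ and pulling back a fixed such decomposition. All monochromatic cycles have length at least $p^\ell\ge L^2$.

The generators outside the bundles that have order at least $L$ form \emph{pairs} $\{\pm s\}$. At most $\sqrt d$ generators are left. As $d$ is even, we can split them into sets $W$, each of the form $\{\pm s\}$ with $s\ne-s$ or consisting of two involutions. The components of $\Cay(A,W)$ are cycles of some length $m$ with $3\le m<L$, which we call \emph{rings}.

Give each $W$ its own \emph{partner}, which is either a pair of order at least $L^3$ or a bundle that detects no element of $\gen W$. By Claim~\ref{cl:bundles}, there are $\Omega(d)$ choices. If the partner is a bundle $U$, extend $\varphi$ by zero on $\gen W$ and choose the origins in the cosets of $\gen{U\cup W}$ instead. The units are the unions of each $W$ with its partner, together with the remaining pairs and bundles. All random choices for different units will be independent.

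\subsection{Labels}

We need to make evenly spaced choices without losing translation invariance or locality. Holroyd, Hutchcroft and Levy \cite[Theorem~1]{HHL} showed that every cycle has a random proper $4$-colouring that is invariant under rotations and reflections, and whose restrictions to any two sets at distance greater than one are independent. Moreover, its law on a proper arc depends only on the length of the arc.

Fix a unit $U$. For each nonzero $g$ within distance $10L$ of $0$ in $\Cay(A,U)$, colour the cycles of the map $x\mapsto x+g$ independently in this way. On a cycle of length two, use two distinct uniformly random colours. The \emph{label} of a vertex is the vector of all its colours. There are $O(1)$ possible labels, vertices within distance $10L$ have different labels, and sets at greater distance are labelled independently. Consequently, a greedy choice made in order of labels, in which only nearby objects compete, is determined within a bounded radius.

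\subsection{Lengthening the rings}

Fix a set $W$ and one colour $T$ of its partner. This colour class is invariant under translation by $\gen W$, and its cycles modulo $\gen W$ have length at least $L^2$. So each component of its union with the rings is a cyclic sequence of at least $L^2$ rings, in which consecutive rings are matched by a translation. The \emph{gap} between two consecutive rings contains $m$ squares.

We switch one square in each gap, except that some gaps may be left \emph{empty}, subject to two rules. Any two empty gaps are at distance at least $L$, and each chosen square is shifted by exactly one step around the ring from the previous chosen square. (Staggered switches of this kind are also used in \cite{ELP}.)

\begin{claim}
After these switches, all cycles of both colours have length at least $L$.
\end{claim}
\begin{proofofclaim}
A shorter cycle $Z$ meets an interval of fewer than $L$ rings. Suppose first that $Z$ has the colour of the rings. It would also arise if we switched only the chosen squares that meet this interval. These switches merge whole rings, so the interval lies between two empty gaps, contradicting the first rule.

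Now suppose that $Z$ has colour $T$. Each vertex receives one edge of colour $T$ from each adjacent gap. Since $Z$ does not go beyond its last ring, it meets this ring in exactly the two vertices of the square chosen in the next gap. The gap before this ring must be empty, as its square would otherwise join one of these vertices to a third vertex of the ring. Likewise, the gap after the first ring is empty. By the first rule, these gaps coincide. But then the squares on either side of this gap are in the same position, contradicting the second rule.
\end{proofofclaim}

To choose the squares, order the gaps by the sets of labels on their two rings, and greedily select a maximal set of gaps at pairwise distance at least $4L$. Choose an independent uniform square in each selected gap. Between consecutive selected gaps, choose uniformly among the completions that obey the second rule and have at most one empty gap, at distance at least $L$ from both ends. Such completions exist because, for $N\ge4L$, any two elements of $\ZZ_m$ are joined by a walk with $N$ or $N-1$ steps of $\pm1$.

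\subsection{Placing the pieces}

On each monochromatic cycle, use the labels to select greedily a maximal set of vertices at pairwise distance at least $B$ along the cycle. Move each selected vertex along the cycle by an independent uniform integer in $[-B/10,B/10]$. The resulting vertices cut the cycle into \emph{blocks} with between $0.8B$ and $2.2B$ edges. Given the colouring, any fixed vertex is the end of a block of a given colour with probability at most $5/B$.

Independently in each block, place one track with uniform position and orientation. Then place five combs in turn, each with a uniform length in $\{3,5,7,9\}$ and a uniform position among those edge-disjoint from the earlier pieces. The marked edges of the first comb have type $2$, and all other types are independent and uniform.

\begin{proof}[Proof of Lemma~\ref{lem:scaffold}]
The construction is translation invariant. We have seen that all cycles have length at least $L$, and a monochromatic path with $5B$ edges contains a block, so (S1) holds.

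The state of a site is determined by the labels and by uniform choices from sets of bounded size, all within a bounded distance in $\Cay(A,U)$. This gives the independence in (S2). Only finitely many joint laws are possible for the labels of a bounded number of vertices, which gives the last assertion of (S2).

For (S3), discard the generators in $Y-Y$, those in units that contain a set $W$, and those in bundles that detect an element of $Y-Y$. These are $o(d)$ in total. For any other $c$, the edges are disjoint. If $c$ lies in a pair, they have the same colour. If $c$ lies in a bundle $U$, then those in the same coset of $\gen U$ have the same colour. Different cosets give independent, identically distributed colours from a set of size at most $\ell$, and these agree with probability at least $\ell^{-3}$.

Every piece has at least $B/2$ and at most $2.2B$ available positions, and a path with $M+2$ edges lies inside one block with probability at least $1/2$. This gives (S4)(a) and (b), and (c) follows from a union bound, as $B=1000M$. In (d), with probability at least $1/2$ no given edge touches an end of a block of its colour. In that case, the given edges in any one block form, together with their neighbouring edges, at most four edge-disjoint combs. There is room for the other pieces, so the required outcome has probability bounded below in terms of $M$ alone.
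\end{proof}

\section{Dense cosets}\label{sec:dense}

In this section, we prove Lemma~\ref{lem:dense}. It suffices to show that no sequence as in that lemma consists entirely of counterexamples, so we may pass to subsequences. Implicit constants may now depend on the sequence.

We put a scaffold inside the cosets only. It has slightly too few colours, so we build the missing cycles directly, mostly from marked edges. We then give the unused edges outside the scaffold to its colours, and recolour marked edges to restore all degrees. The reduction to well-connected dense parts is in the spirit of \cite{CHM}.

\subsection{Preparing the cosets}

Since $(1-o(1))d\le|H|=O(d)$, after finitely many replacements of $H$ we may assume that along no subsequence does a proper subgroup of $H$ contain all but $o(d)$ generators.

Suppose that, along a subsequence, nontrivial characters $\chi$ of $H$ satisfy $|\sum_{s\in S\cap H}\chi(s)|=(1-o(1))d$. The sum is real, so all but $o(d)$ of its terms are within $o(1)$ of one sign. A character is equidistributed on its image and $|H|=O(d)$, so $\chi$ has bounded order and these terms equal that sign. By the choice of $H$, the sign is $-1$, we have $\chi^2=1$, and $\chi$ is unique. In this \emph{bipartite case}, let $T=\{s\in S\cap H:\chi(s)=-1\}$. Otherwise let $T=S\cap H$. In either case, delete an involution from $T$ if $|T|$ is odd. Put
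\[n=|H|,\qquad k=|T|/2,\qquad \Delta=d-2k=o(d),\qquad q=\lfloor\Delta/2\rfloor.\]
For some constant $\nu>0$, every eigenvalue of $\Cay(H,T)$, other than those of the trivial character and of $\chi$, has absolute value at most $(1-\nu)2k$.

In the bipartite case, each coset of $H$ has two \emph{sides}, and two of its vertices are \emph{opposite} if they lie on different sides. Otherwise, the whole coset is its only side and any two of its vertices are opposite if they are distinct.

The components of $\Cay(A,T)$ are the cosets, and they are wide. Indeed, at least $Lk$ edges leave a set of size between $L$ and $k$, and by the eigenvalue bound $\Omega(d^2)$ edges leave a set of size between $k$ and $n/2$.

Take the random scaffold on $\Cay(A,T)$, with colours $1,\dots,k$. Let $\gamma\le1/4$ be a small positive constant, to be fixed at the end. Independently, make each marked edge of type $3$ a \emph{reserve} edge with probability $\gamma$, a \emph{terminal} edge with probability $\gamma$, and a \emph{spare} edge otherwise. A terminal edge is \emph{owned} by one of its ends, chosen uniformly. We add these choices to the states and measure the distances for tests in $G$; the proof of Lemma~\ref{lem:typical} is unaffected. In the estimates below, constants in $O(\cdot)$ and $\Omega(\cdot)$ depend on $\gamma$ only where a subscript says so.

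Edges with direction in $S\setminus T$ are \emph{outer}. For $s\in S\setminus H$, the edges $\{x,x+s\}$ with $x$ in a given coset form a perfect matching between two cosets, which we call a \emph{bridge}. The bridges are the edges of a connected multigraph $\Gamma$ of degree $|S\setminus H|$ on $A/H$. Split each bridge into two \emph{halves} of sizes $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$, according to sides in the bipartite case. Split the colours into four \emph{quarters} of nearly equal size.

A colour $i$ \emph{fits} a set of vertices if each of them owns a terminal edge of colour $i$. Let $Y$ be a set of at most four vertices such that $Y-Y$ avoids the unit of $i$. If we orient the cycles of $F_i$, then the edges leaving the vertices of $Y$ are disjoint. So by (S4), the colour $i$ fits $Y$ with probability $\Omega_\gamma(1)$. It follows that the following properties are typical.
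\begin{enumerate}
\item[(D1)] Each vertex meets $O(\gamma d)$ terminal edges and $\Omega_\gamma(d)$ reserve edges. Each colour has $O(\gamma d)$ terminal and reserve edges in each coset.
\item[(D2)] Any set of at most four vertices in one coset, or in two adjacent cosets, is fitted by $\Omega_\gamma(d)$ colours from each quarter.
\item[(D3)] Let $E$ be a half of a bridge. Let $p_i=\Omega_\gamma(1)$ be the probability that $i$ fits a given $e\in E$, and put $\xi_i(e)=p_i^{-1}\mathbf 1[i\text{ fits }e]-1$. Then $\sum_{e\in E}\xi_i(e)=o(d)$ for all $i$, and $\sum_{e\in E}\xi_i(e)\xi_j(e)=o(d)$ whenever $i$ and $j$ belong to different units.
\end{enumerate}
We fix an outcome that satisfies (D1)--(D3), the conclusions of Lemmas~\ref{lem:absorber} and~\ref{lem:connect}, and those of Claims~\ref{cl:paths} and~\ref{cl:walks} below.

\subsection{The missing cycles}

We use the following theorem of K\"uhn, Osthus and Treglown \cite{KOT}.

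\begin{theorem}\label{thm:KOT}
Let $1/N\ll\mu\le\tau\ll\eta<1$, and let $D$ be a digraph on $N$ vertices with all in- and outdegrees at least $\eta N$. Suppose that, for every set $Z$ with $\tau N<|Z|<(1-\tau)N$, at least $|Z|+\mu N$ vertices have at least $\mu N$ inneighbours in $Z$. Then $D$ has a Hamilton cycle.
\end{theorem}

\begin{claim}\label{cl:paths}
Typically, the following holds in every coset, even after deleting at most $\Delta$ reserve edges at each vertex. Any one or two disjoint pairs of opposite vertices can be joined by disjoint paths of reserve edges that together cover the coset.
\end{claim}
\begin{proofofclaim}
Let $\rho_s=\Omega_\gamma(1)$ be the probability that an edge of direction $s\in T$ is a reserve edge. Define a matrix $\Phi$ on the coset by $\Phi_{xy}=\rho_{y-x}^{-1}\mathbf 1[xy\text{ is reserve}]-1$ if $y-x\in T$, and $\Phi_{xy}=0$ otherwise. Then $n^{-4}\operatorname{tr}\Phi^4$ is a test. Its mean is $o(1)$, since a term has mean zero when its first edge lies in a different unit from the other three. So typically $\|\Phi\|=o(d)$.

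Let $n'$ be the size of a side, fix $\tau>0$, and let $Z$ be a subset of a side with $\tau n'\le|Z|\le(1-\tau)n'$. Let $2kf(y)$ be the number of neighbours of $y$ in $Z$ in $\Cay(A,T)$. Then $\sum f=|Z|$, and the eigenvalue bound gives $\sum f(1-f)\ge4\mu n'$, where $\mu=\nu\tau(1-\tau)/4$. Hence
\[|\{f\ge\mu\}|\ge\sum_{f\ge\mu}f+\sum_{f\ge\mu}f(1-f)\ge|Z|+2\mu n'.\]
As $\|\Phi\|=o(d)$, all but $o(d)$ of these vertices have $\Omega_\gamma(\mu d)$ reserve neighbours in $Z$. So, for every fixed $\tau$, subsets of a side expand in the reserve graph as in Theorem~\ref{thm:KOT}, for some constant in place of $\mu$. The minimum degree is linear by (D1). Both properties survive the permitted deletions and the removal of boundedly many vertices.

If there are two pairs, repeated expansion joins the first by a path of bounded length that avoids the second. Remove this path, which keeps the sides balanced. Let $a,b$ be the remaining pair. In the non-bipartite case, direct all edges both ways and replace $a,b$ by one vertex with the outneighbours of $a$ and the inneighbours of $b$. In the bipartite case, use Hall's theorem to extend the pair $ab$ to a perfect matching by reserve edges, direct all other edges from one side to the other, and contract the matching. In both cases, Theorem~\ref{thm:KOT} gives a Hamilton cycle, which corresponds to a spanning path from $a$ to $b$.
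\end{proofofclaim}

If $n$ is odd, we are in the non-bipartite case and $T=S\cap H$. We then set aside one edge fitted by colour $1$ from the larger half of each bridge. By (D3), these \emph{odd edges} can greedily be chosen pairwise disjoint. Whatever the parity of $n$, every half now has $\lfloor n/2\rfloor$ edges.

If $d$ is odd, we next remove a perfect matching of $G$. For even $n$, take alternate edges of a spanning reserve path in each coset. For odd $n$, take the odd edges whose direction is some fixed involution in $S\setminus H$. They cover one vertex of each coset, and we match the others along a spanning reserve path that starts at this vertex. All odd edges not used in this way receive colour $1$. They have an even number of ends in each coset, and if $n$ is odd and $d$ is even then they connect all cosets.

Now we remove $q$ Hamilton cycles of $G$, one at a time. Fix a Hamilton path of $\Gamma$ (see \cite{CQ}). Choose an unused edge from each half of each bridge on this path, so that the chosen edges are disjoint. In the first and last cosets, join the two ends by a spanning reserve path. In every other coset, join the two ends from the previous bridge to the two ends from the next by two reserve paths that cover the coset, each between opposite vertices. Claim~\ref{cl:paths} provides these paths, and the result is a Hamilton cycle. If $\Gamma$ has only one vertex, we simply join the ends of a reserve edge by a spanning reserve path.

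\subsection{Colouring the outer edges}

\begin{claim}\label{cl:demand}
Each bridge can be assigned a set of at most $\lfloor n/2\rfloor-q$ colours that \emph{demand} it, consisting of some of the quarters, possibly with colour $1$ removed, so that the following holds. The bridges demanded by any one colour, together with the odd edges of that colour, connect all cosets.
\end{claim}
\begin{proofofclaim}
Suppose first that $|S\setminus H|\le2$, so that $d\le n+1$. Let every colour demand every bridge, except for colour $1$ if $n$ is odd and $d$ is even. The bound holds because $k+q=\lfloor d/2\rfloor$.

Now suppose that $|S\setminus H|\ge3$. Given a bridge of direction $s$, any $s'\in S\setminus H$ other than $\pm s$ yields a parallel bridge or a $4$-cycle through it in $\Gamma$. So, if we contract all edges of $\Gamma$ outside a set $Y$, the resulting cycle space has dimension at least $|Y|/4$. This dimension is the rank of $Y$ in the cographic matroid. By Edmonds' theorem \cite{Ed}, a matroid in which every set $Y$ has rank at least $|Y|/4$ is covered by four bases. Thus $\Gamma$ has four spanning trees with no edge common to all. Let each quarter demand one of these trees. A bridge is then demanded by at most $3k/4+3$ colours, which suffices as $n>2k$ and $q=o(d)$.
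\end{proofofclaim}

We now colour all remaining outer edges so that each receives a colour that fits it, and adjacent outer edges receive different colours.

First consider the halves one at a time. Let $E$ be the set of unused edges in the current half and let $I$ be the set of colours that demand its bridge, so $|I|\le|E|$. Join $i\in I$ to $e\in E$ if $i$ fits $e$ and no outer edge adjacent to $e$ has colour $i$ yet. The second condition excludes $O(\Delta)=o(d)$ pairs at each $i$ and at each $e$. We check Hall's condition for $I$. Suppose that $I'\subseteq I$ has fewer than $|I'|$ neighbours. By (D3), each colour has $\Omega_\gamma(d)$ neighbours, so $|I'|=\Omega_\gamma(d)$. Also by (D3),
\[\sum_{e\in E}\Big(\sum_{i\in I'}\xi_i(e)\Big)^2=o(d^3).\]
So all but $o(d)$ edges of $E$ are fitted by $\Omega_\gamma(d)$ colours of $I'$, and hence have a neighbour in $I'$. This forces $|I\setminus I'|=o(d)$. But then (D2) shows that every edge of $E$ has a neighbour in $I'$, a contradiction. We can therefore give each colour of $I$ one edge of $E$.

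The two halves of each bridge now have equally many uncoloured edges, and we pair those of one half with those of the other. The outer edges inside one side of a bipartite coset are paired with those inside the other side, which are equal in number. Every other outer edge inside a coset has opposite ends and is left single. By (D2), we can greedily give each pair, and each single edge, a colour that fits its vertices and appears on no adjacent outer edge.

By Claim~\ref{cl:demand}, the outer edges of each colour now connect all cosets. By construction, their ends in each coset can be split into pairs of opposite vertices. We fix such a splitting and call its members the \emph{outer pairs} of that colour.

\subsection{Correcting the degrees}

A vertex now lacks an edge of colour $i$ if it has lost a reserve edge of colour $i$, and has one edge of colour $j$ too many if it lies in an outer pair of colour $j$. We correct this with the following operation.

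Fix a large odd constant $m$. The squares of the eigenvalues of $\Cay(H,T)$ sum to $2kn$, so any two opposite vertices are joined by at least
\[(2k)^m/n-(1-\nu)^{m-2}(2k)^{m-1}=\Omega(d^{m-1})\]
walks of length $m$ in $\Cay(A,T)$. For each colour, fix a direction that it uses with positive probability.

Let $i,j$ be colours from different units. Let $v,w$ be opposite vertices that own terminal edges $\{v,v+\sigma_0\}$ and $\{w,w+\sigma_{m-1}\}$ of colour $j$. Put $\kappa_r=j$ for even $r$ and $\kappa_r=i$ for odd $r$, and for $0<r<m-1$ let $\sigma_r$ be the direction fixed for $\kappa_r$. Given a walk $v=v_0,\dots,v_m=w$, let $Q_r$ be the square spanned by $v_rv_{r+1}$ and its translate by $\sigma_r$. Call the walk \emph{usable} if the $Q_r$ are edge-disjoint squares, the two edges of direction $\sigma_r$ in each $Q_r$ have colour $\kappa_r$, the other two have a common colour, and all these edges except the two terminal ones are spare.

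Switching all $Q_r$ colours a usable walk $j,i,j,\dots,j$. Now exchange $i$ and $j$ along the walk. In total, $v$ and $w$ each gain an edge of colour $i$ and lose one of colour $j$, and no other degree changes. We call this a \emph{transfer} at $vw$ from $j$ to $i$.

\begin{claim}\label{cl:walks}
Typically, every such $(v,w,i,j)$ has $\Omega(d^{m-1})$ usable walks.
\end{claim}
\begin{proofofclaim}
Fix $v,w,i,j$ and possible values of $\sigma_0,\sigma_{m-1}$. If $v_1,\dots,v_{m-1}$ are chosen uniformly from the coset, then any two steps are independent and uniform in $H$, and $v_r-v_{r'}$ is uniform for distinct $r,r'$ with $\{r,r'\}\ne\{0,m\}$. So all but $o(d^{m-1})$ walks have the following properties. Their steps lie in distinct units, other than those of $i$ and $j$. The step $v_{r+1}-v_r$ satisfies (S3) for $Y=\{0,\sigma_r\}$. No inner vertex is close to another vertex of the walk in the unit of $i$ or $j$.

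For such a walk, the requirements on the $4m-2$ non-terminal edges split into independent events, each concerning one or two edges. By (S2)--(S4) and $\gamma\le1/4$, each has probability $\Omega(1)$. The proportion of these walks that meet all the requirements is a test.
\end{proofofclaim}

We now decide which transfers to make. Fix a coset. The removed cycles and matching have total degree $\Delta$, which is also the degree of the outer edges. So each vertex lies in equally many removed reserve edges and outer pairs. We can thus partition these edges and pairs into closed walks $x_1\dots x_{2t}$ that alternate between the two kinds.

Draw each closed walk as a cycle bounding a disc. Inside it, draw a cycle $z_1\dots z_{2t}$, the spokes $x_rz_r$, and the chords $z_rz_{2t+1-r}$ for $1<r<t$. This is a bipartite plane multigraph whose inner faces have length four, apart from one of length two if $t=1$. Greedily identify each $z_r$ with a vertex of the coset opposite to $x_r$, so that the vertices of each inner face are distinct and each vertex of the coset is used $O(\Delta)$ times over all discs. Every edge of a disc then joins opposite vertices.

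Greedily give each inner face a colour that fits its vertices, has not yet been used on a face or an outer edge at any of them, and lies in a different unit from the colours across its edges. Here the colour across a boundary edge is that of the corresponding reserve edge or outer pair. Only $o(d)$ colours are excluded, so (D2) makes this possible.

Since a disc is plane and bipartite, we can give opposite signs to the two sides of each edge so that the signs alternate around every face. Choose them so that the outside of each removed reserve edge is positive. For each edge, request a transfer from the colour on its negative side to the colour on its positive side. Each vertex of an inner face gains and loses the colour of that face once. So the total effect is to restore colour $i$ at the ends of each removed reserve edge of colour $i$, and to take away colour $j$ at each outer pair of colour $j$. This is exactly the correction that we need. By the choice of colours, no terminal edge is needed by two transfers.

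It remains to choose edge-disjoint realizations. For each requested transfer, spread weight $1$ evenly over its usable walks, whose resources are the spare edges of their squares. By Claim~\ref{cl:walks}, prescribing one inner vertex leaves weight $O(1/d)$, and prescribing two leaves weight $O(1/d^2)$. A spare edge $y$ can occur in $Q_r$ in three ways.
\begin{itemize}
\item It has direction $\sigma_r$. Then it prescribes an inner vertex, and its colour is one of the two colours of the transfer. By (D1), each colour occurs in $O(\gamma d)$ transfers in the coset, since each face and each outer pair uses its own terminal edges.
\item It has the other direction and $r\in\{0,m-1\}$. Then it prescribes an inner vertex and meets a terminal edge of the transfer. By (D1), this leaves $O(\gamma d)$ transfers.
\item It has the other direction and $0<r<m-1$. Then it prescribes two inner vertices, and the coset has $O(\Delta n)=o(d^2)$ transfers.
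\end{itemize}
All loads are therefore $O(\gamma)+o(1)$. We fix $\gamma$ so small that they are below $1/(20m)$, apply Lemma~\ref{lem:select}, and perform the selected transfers.

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
Carry out the steps above, and recolour the marked edges of type $2$ as in Lemma~\ref{lem:connect}. Let $N_i$ consist of the outer edges and the marked edges of type $2$ or $3$ that have not been removed and now have colour $i$. All degrees have been restored, so $N_1,\dots,N_k$ is a replacement for the scaffold on $\Cay(A,T)$. Each graph $F_i\cup N_i$ is connected, since the edges of type $2$ connect each coset and the outer edges connect the cosets to each other. By Lemma~\ref{lem:absorber}, the edges of $G$ that have not been removed decompose into $k$ Hamilton cycles. Together with the $q$ removed cycles, and the removed perfect matching if $d$ is odd, they form a Hamilton decomposition of $G$.
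\end{proof}

\end{document}
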